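\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\dg}{\mathsf{deg}}
\newcommand{\cert}{\mathsf{cert}}
\newcommand{\bs}{\mathsf{bs}}
\newcommand{\EQ}{\mathsf{EQ}}
\newcommand{\dens}{\mathsf{d}}
\newcommand{\supp}{\mathrm{supp}}
\renewcommand{\epsilon}{\varepsilon}

\title{The Optimal Exponent in Lifting for Arbitrary Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

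\begin{document}
\maketitle

\begin{abstract}
We prove that every $f:\{0,1\}^n\to\{0,1\}$ and every gadget $g:\calX\times\calY\to\{0,1\}$ of rank at least $4$ satisfy
\[
D(f\circ g)=\Omega\Big(\sqrt{\DT(f)\cdot D(g)}\Big),
\]
where $D$ is deterministic communication complexity and $\DT$ is decision tree complexity. Iyer's lifting theorem for arbitrary gadgets gave $\Omega(\DT(f)^{1/6}\sqrt{D(g)})$. Our exponent of $\DT(f)$ is optimal: there are total functions $f$ for which $D(f\circ g)=O(\sqrt{\DT(f)\log\DT(f)}\cdot D(g))$ whenever $g$ is equality, on any number of bits. In particular, no lower bound on $D(g)$ guarantees $D(f\circ g)=\Omega(\DT(f)\cdot D(g))$. We also show that Iyer's theorem holds with certificate complexity in place of sensitivity, and that decision tree complexity lifts linearly through every gadget for which $D(g)/\log\rk(g)$ exceeds a constant multiple of $\log n$.
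\end{abstract}

\section{Introduction}

Suppose that $f$ needs many queries and that $g$ needs a lot of communication. With no other information about the two functions, how much communication must their composition need? For $f:\{0,1\}^n\to\{0,1\}$ and a \emph{gadget} $g:\calX\times\calY\to\{0,1\}$, the composition is
\[
f\circ g(x,y):=f(g^n(x,y)),\qquad\text{where } g^n(x,y):=(g(x_1,y_1),\ldots,g(x_n,y_n)).
\]
We write $D(\cdot)$ for deterministic communication complexity, $\rk(\cdot)$ for the real rank of the communication matrix, and $C(\cdot)$ for the least number of monochromatic rectangles that cover this matrix, so that $D\geq\log C$. The sensitivity, block sensitivity, certificate complexity, degree and decision tree complexity of $f$ are denoted $\mathsf s(f)$, $\bs(f)$, $\cert(f)$, $\dg(f)$ and $\DT(f)$. They satisfy $\mathsf s\leq\bs\leq\cert\leq\DT$ and $\dg\leq\DT$. Simulating a decision tree shows that $D(f\circ g)\leq\DT(f)\cdot D(g)$.

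\subparagraph*{Lower Bounds for Arbitrary Gadgets.}
The direct sum theorem of Feder, Kushilevitz, Naor and Nisan \cite{FKNN} and the XOR lemma of Iyer and Rao \cite{IR} give lower bounds for particular ways of combining copies of an arbitrary gadget. Iyer extended the latter to all outer functions.

\begin{theorem}[\cite{Iyer}]\label{thm:iyer}
If $D(g)$ is at least a suitable constant, then for every $f$,
\[
\log C(f\circ g)\geq\mathsf s(f)\cdot\bigg(\frac{\Omega(D(g))}{\log\rk(g)}-\log\rk(g)\bigg).
\]
\end{theorem}

From this he derived $D(f\circ g)=\Omega(\DT(f)^{1/6}\sqrt{D(g)})$, and he raised the exponent to $1/3$ for gadgets with a certain symmetry. He suggested that the truth is $\Omega(\DT(f)\cdot D(g))$ once the gadget is complex enough. We prove three bounds of the same shape as Theorem~\ref{thm:iyer}.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a constant $c>0$ such that, for every non-constant $f:\{0,1\}^n\to\{0,1\}$ and every $g$ with $\rk(g)\geq4$,
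\begin{align}
\log C(f\circ g)&\geq\frac{\DT(f)}{\dg(f)}\cdot\frac{c\cdot D(g)}{\log\rk(g)},\label{eq:a}\\
\log C(f\circ g)&\geq\cert(f)\cdot\bigg(\frac{c\cdot D(g)}{\log\rk(g)}-\log\rk(g)\bigg),\label{eq:b}\\
D(f\circ g)&\geq\DT(f)\cdot\bigg(\frac{c\cdot D(g)}{\log\rk(g)}-\log(2n)\bigg).\label{eq:c}
\end{align}
\end{theorem}

Since $D(g)\leq\rk(g)+1$, the hypothesis holds whenever $D(g)\geq5$. Inequality~\eqref{eq:b} contains Theorem~\ref{thm:iyer}, and $\cert(f)$ can be as large as $\Omega(\mathsf s(f)^3)$ \cite{Pab}. Like Theorem~\ref{thm:iyer}, it is informative only when $D(g)$ exceeds a large multiple of $\log^2\rk(g)$. Inequality~\eqref{eq:a} has no subtracted term, so it is informative for every gadget. Together with a rank bound, it gives the following.

\begin{corollary}\label{cor}
For every $f$ and every $g$ with $\rk(g)\geq4$, we have $D(f\circ g)=\Omega\big(\sqrt{\DT(f)\cdot D(g)}\big)$.
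\end{corollary}

\subparagraph*{Limits of Lifting for Arbitrary Gadgets.}
The exponent of $\DT(f)$ in Corollary~\ref{cor} cannot be increased. Let $\EQ_m$ be equality on $m$-bit strings, which has rank $2^m$ and communication complexity $m+1$.

\begin{theorem}\label{thm:upper}
For every power of two $\ell\geq4$ there is a total Boolean function $f$ with $\DT(f)\geq\ell^2/(2\log\ell)$ such that $D(f\circ\EQ_m)=O(\ell m)$ for all $m\geq1$. In particular,
\[
D(f\circ\EQ_m)=O\Big(\sqrt{\DT(f)\log\DT(f)}\cdot D(\EQ_m)\Big).
\]
\end{theorem}

The parameter $m$ is unrestricted. So no lower bound on $D(g)$ or $\rk(g)$, even one that depends on $n$, implies $D(f\circ g)=\Omega(\DT(f)\cdot D(g))$. Loff and Mukhopadhyay \cite{LM} showed that equality fails to lift the decision tree complexity of \emph{partial} functions. We obtain a total function by combining a checksum in the spirit of their example with a pointer function in the style of \cite{GPW,ABBLSS}.

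\subparagraph*{Other Related Work.}
Linear lifting of $\DT$ is known for the index gadget \cite{RM,GPW}, for gadgets with hitting distributions \cite{CKLM}, and for gadgets of small discrepancy \cite{CFKMP,MM}. In each case the gadget grows with $n$. Inequality~\eqref{eq:c} gives a sufficient condition that involves only $D(g)$ and $\rk(g)$. G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ} lifted certificate complexity through inner product on $\Theta(\log n)$ bits, and Pabbaraju \cite{Pab} did so through a constant-size gadget for one family of outer functions. Zhang \cite{Zhang} lifted block sensitivity through gadgets that contain both AND and OR; see \cite{AFS} for a systematic study of which gadgets lift. For Zhang's gadgets, known results already give $D(f\circ g)=\Omega(\sqrt{\DT(f)\log\rk(g)})$, and we reuse his reduction in one case of our proof.

\subparagraph*{Techniques.}
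Let $\kappa(g)$ be the largest number $\kappa$ such that, in some submatrix of $g$, every monochromatic rectangle has density at most $2^{-\kappa}$. We sharpen the protocol of Nisan and Wigderson \cite{NW} to show that $\kappa(g)+1=\Omega(D(g)/\log\rk(g))$. The main new ingredient is the next lemma.

\begin{lemma}\label{lem:subcube}
Suppose that $C(f\circ g)\leq2^T$ and $\kappa(g)\geq44$. Then $f$ is constant on a subcube of codimension at most $8T/\kappa(g)$. If also $\kappa(g)\geq c_1\log\rk(g)$, for a suitable absolute constant $c_1$, then every point of $\{0,1\}^n$ lies in such a subcube.
\end{lemma}

Iyer's entropy argument changes one gadget value at a time inside a large rectangle. We need to change almost all of them at once. Since $\kappa(g)$ may be a constant, we cannot take a union bound over the coordinates. Instead we remove the coordinates one by one, as Frankl and R\"odl \cite{FR} do for forbidden intersections, and make sure that each removal loses nothing.

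In a single coordinate, Alice has a nonnegative weight function $a$ on the rows and Bob has one, $b$, on the columns. A fair coin selects a player, say Alice, and we sample a short list of rows. Alice reports the average of $a$ on the list. Bob reports the mean of $b$ if every listed row takes both values on the support of $b$, and reports zero otherwise. If both reports are positive, then both gadget values are available. After a rescaling, each report has the same mean as the player's function and a much smaller variance. The variance saved pays for the cases in which the coordinate has to be fixed.

Lemma~\ref{lem:subcube} gives \eqref{eq:b}, and it gives \eqref{eq:a} when $\kappa(g)\geq44$. The remaining gadgets either fall under Zhang's reduction or contain equality on three symbols, up to negation. We treat the latter with an entropy argument. Inequality~\eqref{eq:c} is proved by adapting the simulation of Raz and McKenzie \cite{RM}.

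\subparagraph*{Organization.}
Section~\ref{sec:prelim} lists the facts we use, and Section~\ref{sec:lemma} proves Lemma~\ref{lem:subcube}. Section~\ref{sec:main} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}, and Section~\ref{sec:upper} contains the proof of Theorem~\ref{thm:upper}.

\section{Preliminaries}\label{sec:prelim}

All sets are finite, $\log$ is to base $2$, and $H$ is Shannon entropy. We identify a gadget with its matrix. The density $\dens(S)$ of a set is the fraction of the ambient set that it occupies. A subcube is a product $L_1\times\cdots\times L_n$ of nonempty subsets of $\{0,1\}$. Coordinate $i$ is \emph{fixed} if $|L_i|=1$, and the codimension is the number of fixed coordinates.

The certificate complexity $\cert(f)$ is the least $k$ such that every point lies in a subcube of codimension at most $k$ on which $f$ is constant. The block sensitivity $\bs(f)$ is the largest number of disjoint sets of coordinates such that, at one common input, flipping any one of the sets changes $f$. Sensitivity is defined in the same way with singletons. The \emph{monomials} of $f$ are the sets $M$ for which $\prod_{i\in M}z_i$ has a nonzero coefficient in the real multilinear polynomial for $f$. The largest size of a monomial is $\dg(f)$.

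\begin{fact}[\cite{Mid}]\label{fact:mid}
$\DT(f)\leq\bs(f)\cdot\dg(f)$.
\end{fact}

\begin{fact}\label{fact:monomials}
A Boolean function of degree $d$ has at most $8^d$ monomials.
\end{fact}

Indeed, the polynomial has integer coefficients, so the Fourier coefficients of $1-2f$ are multiples of $2^{-d}$. Their squares sum to $1$, so at most $4^d$ are nonzero. Each corresponding character expands into at most $2^d$ monomials.

We use the following results about communication matrices.

\begin{fact}[\cite{Iyer}]\label{fact:rank}
If $\rk(g)\geq2$ and $f$ is non-constant, then $D(f\circ g)\geq\log\rk(f\circ g)\geq\dg(f)\cdot\log(\rk(g)-1)$.
\end{fact}

\begin{fact}[\cite{KW}]\label{fact:udisj}
Let $A,B$ be families of subsets of $[k]$ such that no pair in $A\times B$ has an intersection of size exactly one. Then $A\times B$ contains at most $2^k$ of the $3^k$ disjoint pairs.
\end{fact}

\begin{fact}[see \cite{RY}]\label{fact:standard}
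A function computed by a protocol with $L\geq2$ leaves has communication complexity $O(\log L)$. In the $2^j\times2^j$ inner product matrix, every monochromatic rectangle has density at most $2^{-j}$.
\end{fact}

\begin{fact}[Sauer--Shelah]\label{fact:sauer}
Let $S\subseteq\{0,1\}^r$ be nonempty, and let $v$ be the largest size of a set of coordinates on which $S$ takes all possible values. Then $|S|\leq(r+1)^v$.
\end{fact}

\section{Proof of Lemma~\ref{lem:subcube}}\label{sec:lemma}

Let $\pi$ be a distribution on a submatrix $X\times Y$ of $g$ whose marginals $\mu$ and $\nu$ have full support on $X$ and $Y$. For $a:X\to\mathbb R$ put $\bar a=\E_\mu[a]$, $\|a\|^2=\E_\mu[a^2]$ and $\sigma_a^2=\|a\|^2-\bar a^2$. We use the same notation for $b:Y\to\mathbb R$, with $\nu$ in place of $\mu$. For nonempty $V\subseteq Y$, let $V^\circ\subseteq X$ be the set of rows that are constant on $V$. For nonempty $U\subseteq X$, let $U^\circ\subseteq Y$ be the set of columns that are constant on $U$.

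\begin{definition}\label{def:good}
For $\beta,\gamma\in(0,1]$, the distribution $\pi$ is \emph{$(\beta,\gamma)$-good} if
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $\pi(x,y)\leq\mu(x)\nu(y)/\beta$ for all $x,y$;
\item $\E_\pi[a(x)b(y)]\leq\bar a\bar b+(1-\beta)\sigma_a\sigma_b$ for all $a,b$;
\item $\mu(V^\circ)\nu(V)\leq\gamma(1-\nu(V))$ and $\nu(U^\circ)\mu(U)\leq\gamma(1-\mu(U))$ for all nonempty $U,V$.
\end{enumerate}
\end{definition}

We first show that good distributions yield subcubes, and then construct them.

\begin{lemma}\label{lem:rectangle}
Let $\pi_1,\ldots,\pi_n$ be $(\beta,\gamma)$-good, and suppose that $\theta:=16\gamma^{1/4}\beta^{-3/2}<1$. If a rectangle $R$ has probability at least $2^{-T}$ under $\pi_1\times\cdots\times\pi_n$, then $g^n(R)$ contains a subcube of codimension at most $T/\log(1/\theta)$. Each fixed coordinate $i$ is fixed to a value that $g$ takes on the support of $\pi_i$.
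\end{lemma}

The work is in the following statement about one coordinate.

\begin{claim}\label{claim:local}
Let $\pi$ be $(\beta,\gamma)$-good, with $\theta<1$. There are a finite set $\Omega$, nonempty labels $L(\omega)\subseteq\{0,1\}$ for $\omega\in\Omega$, and numbers $u_\omega(a),v_\omega(b)\geq0$, defined for all nonnegative functions $a$ on $X$ and $b$ on $Y$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sum_\omega u_\omega(a)^2\leq\|a\|^2$ and $\sum_\omega v_\omega(b)^2\leq\|b\|^2$;
\item if $u_\omega(a)v_\omega(b)>0$, then $g$ takes every value of $L(\omega)$ on $\supp(a)\times\supp(b)$;
\item $\E_\pi[a(x)b(y)]\leq\sum_\omega\theta^{2-|L(\omega)|}\,u_\omega(a)v_\omega(b)$.
\end{enumerate}
A label $\{e\}$ is used only if $g$ takes the value $e$ on the support of $\pi$.
\end{claim}

\begin{proof}
Put $t=\lceil\gamma^{-1/2}\rceil$ and $\epsilon=4\sqrt\gamma$. Then
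\[
t\gamma+2/t\leq\epsilon=\theta^2\beta^3/64<\beta^3/64.
\]
We set $u_\omega(0)=v_\omega(0)=0$, and assume from now on that $a$ and $b$ have nonempty supports $U$ and $V$. Define
\[
P_a=1-(1-\nu(U^\circ))^t,\qquad P_b=1-(1-\mu(V^\circ))^t.
\]
Cauchy--Schwarz gives $\bar a^2\leq\mu(U)\|a\|^2$, so $\sigma_a^2\geq\bar a^2(1-\mu(U))/\mu(U)$. By (G3),
\begin{equation}\label{eq:P}
\nu(U^\circ)\leq P_a\qquad\text{and}\qquad\bar a^2P_a\leq t\,\bar a^2\nu(U^\circ)\leq t\gamma\sigma_a^2.
\end{equation}

A random \emph{test} $\tau$ is, with probability $1/2$, a list of $t$ independent rows drawn from $\mu$. Otherwise it is a list of $t$ independent columns drawn from $\nu$. Let $p(\tau)$ be its probability, and define
\[
\phi_a(\tau)=\frac1{1-P_a/2}\cdot
\begin{cases}
\frac1t\sum_ja(x_j)&\text{if $\tau$ lists rows }x_1,\ldots,x_t,\\[2pt]
\bar a\cdot\one[y_1,\ldots,y_t\notin U^\circ]&\text{if $\tau$ lists columns }y_1,\ldots,y_t.
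\end{cases}
\]
Define $\psi_b(\tau)$ in the same way, with rows and columns exchanged. Then $\E[\phi_a]=\bar a$, and \eqref{eq:P} gives
\begin{equation}\label{eq:variance}
\E[\phi_a^2]=\frac{\bar a^2}{1-P_a/2}+\frac{\sigma_a^2}{2t(1-P_a/2)^2}
\leq\bar a^2(1+P_a)+\frac{2\sigma_a^2}t\leq\bar a^2+\epsilon\sigma_a^2.
\end{equation}
The same holds for $\psi_b$.

Call $a$ \emph{spiky} if $\bar a<\beta\|a\|/8$, and \emph{flat} otherwise. Let $s_a$ be $1$ if $a$ is spiky and $0$ if it is flat, and put $\Lambda_a=(2/\beta)^{s_a}$. Define $s_b$ and $\Lambda_b$ likewise. For $e\in\{0,1\}$ let
\[
a_e(y)=\E_\pi\big[a(x)\one[g(x,y)=e]\;\big|\;y\big],\qquad
b_e(x)=\E_\pi\big[b(y)\one[g(x,y)=e]\;\big|\;x\big].
\]
By (G1), we have $a_0+a_1\leq\bar a/\beta$ and $b_0+b_1\leq\bar b/\beta$ pointwise.

The set $\Omega$ has four kinds of elements, listed below. Here $x\in X$, $y\in Y$, and $e$ ranges over the values of $g$ on the support of $\pi$.
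\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c}
\omega&L(\omega)&u_\omega(a)&v_\omega(b)\\\hline
\tau&\{0,1\}&\sqrt{p(\tau)}\,\Lambda_a\phi_a(\tau)&\sqrt{p(\tau)}\,\Lambda_b\psi_b(\tau)\\
\star&\{0,1\}&(1-s_a)\sqrt{1-\beta/2}\;\sigma_a&(1-s_b)\sqrt{1-\beta/2}\;\sigma_b\\
(x,e)&\{e\}&\frac12\sqrt{\mu(x)}\,s_a\,a(x)&\frac2\theta\sqrt{\mu(x)}\,b_e(x)\big(P_b+\one[x\in V^\circ]\big)\\
(y,e)&\{e\}&\frac2\theta\sqrt{\nu(y)}\,a_e(y)\big(P_a+\one[y\in U^\circ]\big)&\frac12\sqrt{\nu(y)}\,s_b\,b(y)
\end{array}
\]

\emph{Proof of (i).} By \eqref{eq:P}, the elements $(y,e)$ contribute at most
\[
\frac{4\bar a^2}{\theta^2\beta^2}\big(2P_a^2+2\nu(U^\circ)\big)
\leq\frac{16\bar a^2P_a}{\theta^2\beta^2}
\leq\frac{16\epsilon}{\theta^2\beta^2}\,\sigma_a^2=\frac\beta4\,\sigma_a^2
\]
to $\sum_\omega u_\omega(a)^2$. If $a$ is flat, then by \eqref{eq:variance} the whole sum is at most
\[
\bar a^2+\epsilon\sigma_a^2+(1-\beta/2)\sigma_a^2+(\beta/4)\sigma_a^2\leq\|a\|^2.
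\]
If $a$ is spiky, the tests contribute at most $(4/\beta^2)(\beta^2/64+\epsilon)\|a\|^2\leq\|a\|^2/8$, and the elements $(x,e)$ contribute at most $\|a\|^2/2$. The whole sum is then at most $7\|a\|^2/8$. The bound for $b$ is symmetric.

\emph{Proof of (ii).} Suppose that $u_\omega(a)v_\omega(b)>0$. If $\omega$ is a list of rows, then one of them lies in $U\setminus V^\circ$, and this row takes both values on $V$. If $\omega=(x,e)$, then $x\in U$ and $b_e(x)>0$, so row $x$ takes the value $e$ on $V$. Lists of columns and the elements $(y,e)$ are symmetric. If $\omega=\star$, then $a$ and $b$ are flat, so $\mu(U)\nu(V)\geq(\beta^2/64)^2>\epsilon^2/16=\gamma$. By (G3) we have $U\not\subseteq V^\circ$, and again both values occur.

\emph{Proof of (iii).} Suppose first that $a$ and $b$ are flat. By \eqref{eq:variance}, the variances of $\phi_a$ and $\psi_b$ are at most $\epsilon\sigma_a^2$ and $\epsilon\sigma_b^2$. So the tests and $\star$ together contribute
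\[
\E[\phi_a\psi_b]+(1-\beta/2)\sigma_a\sigma_b\geq\bar a\bar b+(1-\beta/2-\epsilon)\sigma_a\sigma_b,
\]
which is at least $\E_\pi[a(x)b(y)]$ by (G2).

Otherwise, by symmetry, we may assume that $a$ is spiky. The lists of rows then contribute at least
\[
\frac2\beta\cdot\frac12\cdot\bar b\,(1-\mu(V^\circ))^{t-1}\E_\mu\big[a\cdot\one[x\notin V^\circ]\big]
\geq\E_\mu\big[a\,(b_0+b_1)(1-P_b)\one[x\notin V^\circ]\big].
\]
The elements $(x,e)$, with their factor $\theta$, contribute exactly $\E_\mu[a\,(b_0+b_1)(P_b+\one[x\in V^\circ])]$. The two contributions add up to at least $\E_\mu[a\,(b_0+b_1)]=\E_\pi[a(x)b(y)]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rectangle}]
Expectations are under the product of the $\pi_i$, and norms are under its marginals. All subcubes below have fixed values as in the last sentence of the lemma. We prove by induction on $n$ that, if $a,b\geq0$ and $\E[a(x)b(y)]>0$, then $g^n(\supp(a)\times\supp(b))$ contains a subcube whose codimension $k$ satisfies
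\[
\E[a(x)b(y)]\leq\theta^k\|a\|\|b\|.
\]
The lemma follows by taking $a$ and $b$ to be the indicators of the two sides of $R$.

The case $n=0$ is trivial. For $n\geq1$, apply Claim~\ref{claim:local} to $\pi_n$, and define functions of the first $n-1$ coordinates by $a^\omega(x')=u_\omega(a(x',\cdot))$ and $b^\omega(y')=v_\omega(b(y',\cdot))$. By (iii),
\[
\E[a(x)b(y)]\leq\sum_\omega\theta^{2-|L(\omega)|}\E[a^\omega(x')b^\omega(y')].
\]
For each positive term, the induction hypothesis gives a subcube $Q_\omega\subseteq g^{n-1}(\supp(a^\omega)\times\supp(b^\omega))$. By (ii), the subcube $Q_\omega\times L(\omega)$ lies in $g^n(\supp(a)\times\supp(b))$. Let $k$ be the least codimension among these subcubes. The displayed sum is then at most $\theta^k\sum_\omega\|a^\omega\|\|b^\omega\|$. By Cauchy--Schwarz and (i), this is at most $\theta^k\|a\|\|b\|$.
\end{proof}

It remains to find good distributions. Write $\kappa=\kappa(g)\geq44$ and $\delta=2^{-\kappa}$. We pass to a submatrix in which every monochromatic rectangle has density at most $\delta$, and measure densities in this submatrix.

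\begin{claim}\label{claim:product}
The uniform distribution on some submatrix of $g$ is $(1,64\delta)$-good.
\end{claim}

\begin{proof}
Start with $X$ and $Y$ equal to the sets of all rows and columns. Whenever a monochromatic rectangle $U\times V\subseteq X\times Y$ satisfies
\[
\dens(V)\geq1/4\qquad\text{and}\qquad\dens(U)>16\delta\cdot\dens(Y\setminus V),
\]
delete $U$ from $X$. Do the same with rows and columns exchanged, until no deletion is possible.

We show by induction that, for each value $e$, the rows deleted because of rectangles of value $e$ have total density at most $4\delta$, and likewise for the columns. Consider a deletion of rows. Let $U_1\times V_1,\ldots,U_m\times V_m$ be the rectangles of this value that have caused row deletions, the last being the current one. Since $\dens(V_m)\geq1/4$, we have $\dens(U_m)\leq4\delta$. So the disjoint union $U^*$ of the $U_j$ has density at most $8\delta$. The current set $Y$ has density at least $1-8\delta\geq3/4$, and it has only shrunk over time. Hence $V^*=Y\cap V_1\cap\cdots\cap V_m$ has density at least $3/4-\dens(U^*)/(16\delta)\geq1/4$. The rectangle $U^*\times V^*$ is monochromatic, so $\dens(U^*)\leq4\delta$, as required.

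The final sets $X$ and $Y$ thus have density at least $3/4$. The uniform distribution on $X\times Y$ satisfies (G1) and (G2) with $\beta=1$. For (G3), note that $V^\circ\times V$ is a union of two monochromatic rectangles. If $\dens(V)\geq1/4$, the stopping condition gives $\mu(V^\circ)\leq\frac43\cdot32\delta\,(1-\nu(V))$. Otherwise $1-\nu(V)\geq2/3$ and $\mu(V^\circ)\nu(V)\leq\frac{16}9\cdot2\delta$. In both cases the first half of (G3) holds with $\gamma=64\delta$. The second half is symmetric.
\end{proof}

\begin{claim}\label{claim:value}
Let $r=\rk(g)$ and $\alpha=1/(8(r+1))$, and suppose that $\delta\leq\alpha^4/16$. For each $e\in\{0,1\}$ there is an $(\alpha^4/3,\,4\delta/\alpha^4)$-good distribution supported on $g^{-1}(e)$.
\end{claim}

\begin{proof}
We begin with an observation of Gavinsky and Lovett \cite{GL}, also used in \cite{Iyer}: in a rectangle of density more than $4\delta$, each value fills more than a $2\alpha$ fraction of the entries. Suppose that some value does not. Then it fills at most a $4\alpha$ fraction of each of at least half the rows of the rectangle. Its indicator matrix has rank at most $r+1$, so at most $r+1$ of these rows span the others. Their supports cover at most half the columns. The remaining columns give a monochromatic rectangle of density more than $\delta$, a contradiction.

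It follows that the rows in which some value fills at most a $2\alpha$ fraction have density at most $8\delta\leq\alpha$. The same is true of the columns. Deleting these rows and columns leaves a submatrix $X\times Y$ of density at least $1/2$. Relative to $X\times Y$:
\begin{itemize}
\item each value fills at least an $\alpha$ fraction of every row, of every column, and of every rectangle of density at least $\alpha^2$;
\item every monochromatic rectangle has density at most $2\delta$.
\end{itemize}
Let $\pi$ be uniform on the entries of $X\times Y$ with value $e$. Let $q,q(x),q(y)\in[\alpha,1]$ be the fractions of such entries in $X\times Y$, in row $x$ and in column $y$. Then $\mu(x)=q(x)/(q|X|)$ and $\nu(y)=q(y)/(q|Y|)$, so both marginals are pointwise within a factor $1/\alpha$ of uniform. Also $\pi(x,y)/(\mu(x)\nu(y))\leq q/(q(x)q(y))\leq\alpha^{-2}$, which gives (G1).

For (G3), we have $\mu(V^\circ)\nu(V)\leq4\delta/\alpha^2$. If $V^\circ$ is nonempty, then $V$ misses at least an $\alpha$ fraction of $Y$, so $1-\nu(V)\geq\alpha^2$. This proves the first half of (G3), and the second half is symmetric.

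For (G2), define $K:L^2(\nu)\to L^2(\mu)$ by $Kb(x)=\E_\pi[b(y)\mid x]$, and let $\lambda$ be its norm on functions of mean zero. The operator $KK^*K$ has norm $\lambda^3$ on such functions. It describes three steps of the random walk on the bipartite graph whose edges are the entries with value $e$. The walks from $x$ to $y$ correspond to the edges between the neighborhood of $y$ and that of $x$, and there are at least $\alpha^3|X||Y|$ of these. So the transition probability from $x$ to $y$ is at least $\alpha^3/|Y|\geq\alpha^4\nu(y)$. Hence
\[
KK^*Kb=\alpha^4\,\bar b+(1-\alpha^4)K'b,
\]
where $K'$ is the operator of a Markov kernel that carries $\mu$ to $\nu$. By Jensen's inequality $K'$ has norm at most $1$. Thus $\lambda^3\leq1-\alpha^4$ and $\lambda\leq1-\alpha^4/3$, which is (G2).
\end{proof}

We can now prove Lemma~\ref{lem:subcube}. Under any distribution, some rectangle $R$ of the cover has probability at least $2^{-T}$, and $f$ is constant on $g^n(R)$. For the first assertion, apply Lemma~\ref{lem:rectangle} with every $\pi_i$ given by Claim~\ref{claim:product}. Here $\log(1/\theta)=\kappa/4-11/2\geq\kappa/8$.

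For the second assertion, fix a point $z$, and let $\pi_i$ be given by Claim~\ref{claim:value} with $e=z_i$. Here $\theta=O(2^{-\kappa/4}r^7)$. If $c_1$ is large enough, the hypothesis of the claim holds and $\log(1/\theta)\geq\kappa/8$. Every fixed coordinate $i$ of the resulting subcube is fixed to $z_i$, so the subcube contains $z$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Write $r=\rk(g)$, $\kappa=\kappa(g)$ and $T=\log C(f\circ g)\geq1$. The argument of Nisan and Wigderson \cite{NW} gives $D(g)=O(\kappa\log r+\log^2r)$. We remove the term $\log^2r$ by bounding the number of distinct rows more carefully.

\begin{lemma}\label{lem:nw}
If $r\geq2$, then $D(g)=O((\kappa+1)\log r)$.
\end{lemma}

\begin{proof}
Delete repeated rows and columns. Suppose that the rows take all possible values on some $v\geq1$ columns. Then $g$ contains an inner product matrix of order more than $v/2$, so $v<2^{\kappa+1}$ by Fact~\ref{fact:standard}. A row is determined by its entries in $r$ columns that span the column space. By Fact~\ref{fact:sauer} there are at most $(r+1)^{2^{\kappa+1}}$ rows, and the same bound holds for the columns.

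While the current matrix has rank $r'\geq2$, choose in it a monochromatic rectangle $U\times V$ of density at least $2^{-\kappa}$. By the Frobenius rank inequality, the rank of the rows in $U$ and the rank of the columns in $V$ add up to at most $r'+1$. So one of them, say the first, is at most $(r'+1)/2\leq3r'/4$. Alice announces whether her row lies in $U$, and the players continue on the resulting submatrix. Once the rank is at most $1$, two more bits suffice.

A yes multiplies the rank by at most $3/4$, so there are at most $h=\lceil\log_{4/3}r\rceil$ of them on any path. A no multiplies the number of entries by at most $1-2^{-\kappa}$. So the number of these on any path is at most $m=\lfloor4^{\kappa+1}\ln(r+1)\rfloor\leq4^{\kappa+1}h$. The protocol therefore has at most $4\binom{m+h}h=2^{O((\kappa+1)h)}$ leaves, and Fact~\ref{fact:standard} completes the proof.
\end{proof}

\subsection{Proof of Inequality~\eqref{eq:a}}

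Let $d=\dg(f)$. For every restriction $f'$ of $f$, the matrix $f'\circ g$ is a submatrix of $f\circ g$, so it too has a cover of size at most $2^T$.

Suppose first that $\kappa\geq44$. By Lemma~\ref{lem:subcube}, each non-constant restriction $f'$ can be made constant by fixing at most $8T/\kappa$ variables. These variables meet every monomial of $f'$ of largest size, since a monomial they missed would keep its coefficient. Querying them lowers the degree, whatever the answers are. Hence $\DT(f)\leq8Td/\kappa$, and \eqref{eq:a} follows from Lemma~\ref{lem:nw}.

Now suppose that $\kappa<44$. Then $D(g)/\log r=O(1)$ by Lemma~\ref{lem:nw}, so it suffices to prove $\DT(f)=O(Td)$. There are two cases.

In the first case, for each $e\in\{0,1\}$, some $2\times2$ submatrix of $g$ has exactly three entries equal to $e$. We use the reduction of Zhang \cite{Zhang}. Index this submatrix so that $g(x^e_s,y^e_t)=e\oplus st$ for $s,t\in\{0,1\}$. Let $z$ have $k=\bs(f)$ disjoint sensitive blocks. Given $S,S'\subseteq[k]$, for each coordinate $i$ in block $j$, Alice uses $x^{z_i}_{\one[j\in S]}$ and Bob uses $y^{z_i}_{\one[j\in S']}$. Outside the blocks they use $x^{z_i}_0$ and $y^{z_i}_0$. The gadget values are $z$ with the blocks in $S\cap S'$ flipped. So $f\circ g$ equals $f(z)$ on disjoint pairs, and $1-f(z)$ when $|S\cap S'|=1$. Fact~\ref{fact:udisj} gives $2^T\geq(3/2)^k$, and Fact~\ref{fact:mid} gives $\DT(f)=O(Td)$.

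In the second case, there is a value $e$ with no such submatrix. Then two rows that have the value $e$ in a common column are equal. So the distinct nonzero rows of the indicator matrix of $e$ have disjoint supports. This matrix has rank at least $r-1\geq3$, and therefore contains a $3\times3$ identity matrix. Negating $g$ together with all inputs of $f$ changes none of $T$, $d$ and $\DT(f)$. After passing to a submatrix, we may thus assume that $g$ is equality on $\{1,2,3\}$. Below, $1_S$ is the indicator vector of $S\subseteq[n]$.

\begin{claim}\label{claim:eq}
Let $g$ be equality on $\{1,2,3\}$, and suppose that $C(f\circ g)\leq2^T$. There are weights $w_i\geq0$ with $\sum_iw_i\leq24T$ such that $\sum_{i\in S}w_i\geq1$ whenever $f(1_S)\neq f(0^n)$.
\end{claim}

\begin{proof}
Some rectangle $R$ of the cover contains at least $2^{-T}6^n$ of the $6^n$ inputs with $g^n(x,y)=0^n$. Let $(x,y)$ be uniform among these inputs of $R$, and put $Z_i=(x_i,y_i)$. As in \cite{BJKS}, toss an independent fair coin for each $i$ to select one of $x_i$ and $y_i$. Let $W_i$ record the coin and the selected symbol. We write $W_{-S}$ for the $W_j$ with $j\notin S$, and define
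\[
w_i=\log6-H(Z_i\mid Z_{<i},W_{-\{i\}})\geq0.
\]

The six possible values of $Z_i$ form a cycle, in which two pairs are adjacent if they agree in one position. The variable $W_i$ names a uniformly random edge at $Z_i$. If $Z_i$ has any distribution $p_1,\ldots,p_6$, listed in cyclic order, then
\[
1-H(Z_i\mid W_i)\geq\frac1{4\ln2}\sum_j(p_j-p_{j+1})^2
\geq\frac1{4\ln2}\sum_j\Big(p_j-\frac16\Big)^2\geq\frac{\log6-H(Z_i)}{24}.
\]
The first step is Pinsker's inequality on each edge, together with $p_j+p_{j+1}\leq1$. The second holds because the least nonzero Laplacian eigenvalue of the $6$-cycle is $1$. The third follows from $\ln(6p_j)\leq6p_j-1$. We apply this bound conditionally on $Z_{<i}$ and $W_{-\{i\}}$, and sum over $i$. The chain rule gives $\sum_iw_i\leq24(n-H(Z\mid W))$. This is at most $24T$, because
\[
H(Z\mid W)=H(Z)+H(W\mid Z)-H(W)\geq(n\log6-T)+n-n\log6.
\]

Now let $f(1_S)\neq f(0^n)$, and condition on a value of $W_{-S}$. Suppose that $(x,y)$ and $(x',y')$ are both possible and that $x_S=y'_S$. For $i\notin S$ we have $x_i=x'_i$ or $y_i=y'_i$, and in either case $x_i\neq y'_i$. So $(x,y')\in R$ has gadget values $1_S$, which is impossible since $R$ is monochromatic. In particular, a value of $Z_S$ and the value obtained by swapping the two players cannot both occur. Thus $Z_S$ takes at most $6^{|S|}/2$ values, and
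\[
|S|\log6-1\geq H(Z_S\mid W_{-S})\geq\sum_{i\in S}H(Z_i\mid Z_{<i},W_{-\{i\}})=|S|\log6-\sum_{i\in S}w_i.\qedhere
\]
\end{proof}

To build a decision tree from these weights, we query a variable that occurs in many monomials. Knop, Lovett, McGuire and Yuan \cite{KLMY} use this strategy to bound the number of answers equal to $0$. We weight the monomials so that both answers make progress.

For a non-constant restriction $f'$, let $\Psi(f')=\sum_M2^{|M|}$, where $M$ ranges over its nonempty monomials. Apply Claim~\ref{claim:eq} to $f'$. Each $M$ contains a minimal nonempty monomial $S$, and such an $S$ satisfies $f'(1_S)\neq f'(0)$. So $\sum_{i\in M}w_i\geq1$, and
\[
\sum_iw_i\sum_{M\ni i}2^{|M|}\geq\Psi(f').
\]
Hence some $i$ has $\sum_{M\ni i}2^{|M|}\geq\Psi(f')/(24T)$, and we query it. Whatever the answer, every monomial of the new restriction is $M\setminus\{i\}$ for some monomial $M$ of $f'$. So $\Psi$ is multiplied by at most $1-1/(48T)$. Initially $\Psi\leq16^d$ by Fact~\ref{fact:monomials}, and $\Psi\geq2$ as long as the function is non-constant. This proves $\DT(f)=O(Td)$, and with it \eqref{eq:a}.\qed

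\subsection{Proof of Inequality~\eqref{eq:b}}

If $\kappa<\max\{44,c_1\log r\}$, then $D(g)=O(\log^2r)$ by Lemma~\ref{lem:nw}, and the right side of \eqref{eq:b} is negative when $c$ is small. Otherwise, the second assertion of Lemma~\ref{lem:subcube} gives $T\geq\cert(f)\cdot\kappa/8$, and Lemma~\ref{lem:nw} gives \eqref{eq:b}.\qed

\subsection{Proof of Inequality~\eqref{eq:c}}

If $\kappa<4\log(64n)$, then by Lemma~\ref{lem:nw} the right side of \eqref{eq:c} is negative when $c$ is small. So assume that $\kappa\geq4\log(64n)$. By the same lemma, it suffices to prove $\DT(f)\leq8D(f\circ g)/\kappa$.

We follow the simulation of \cite{RM}, in the form given in \cite{GPW,CKLM}. The difference is Claim~\ref{claim:query}, which needs only the absence of large monochromatic rectangles. Pass to a submatrix $X\times Y$ whose monochromatic rectangles have density at most $\delta=2^{-\kappa}$. Put $\eta=\sqrt{8\delta}$, so that $16n\eta\leq2^{-\kappa/4}$.

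For $A\subseteq X^I$ and $i\in I\subseteq[n]$, let $A_{-i}$ be the projection that drops coordinate $i$. A \emph{line} of $A$ in direction $i$ is the set of symbols that extend a given point of $A_{-i}$ to a point of $A$. Call $A$ \emph{thick} if it is nonempty and all its lines have density at least $\eta$. The same definitions apply to subsets of $Y^I$.

If $A$ is nonempty and $\dens(A_{-i})\leq\dens(A)/(2n\eta)$ for all $i$, then $A$ has a thick subset of density at least $\dens(A)/2$. To see this, repeatedly delete lines of density below $\eta$. The total density deleted is at most $\sum_i\eta\,\dens(A_{-i})\leq\dens(A)/2$.

\begin{claim}\label{claim:query}
Let $A\subseteq X^I$ and $B\subseteq Y^I$ be thick, and let $i\in I$ and $e\in\{0,1\}$. For some $y^*\in Y$, the sets
\[
A'=\{x\in A:g(x_i,y^*)=e\}_{-i},\qquad B'=\{y\in B:y_i=y^*\}_{-i}
\]
are thick and satisfy $\dens(A')\geq\dens(A_{-i})/2$ and $\dens(B')\geq\dens(B)/2$.
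\end{claim}

\begin{proof}
Let $y^*$ be coordinate $i$ of a uniform point of $B$. By thickness, each value has probability at most $1/(\eta|Y|)$. For a line of $A$ in direction $i$, the columns that equal $1-e$ on the whole line have density at most $\delta/\eta$. So $y^*$ is such a column with probability at most $\delta/\eta^2=1/8$. By Markov's inequality, $\dens(A')<\dens(A_{-i})/2$ with probability at most $1/4$.

Each value of $y^*$ has probability exactly $\dens(B')/(|Y|\dens(B))$, so $\dens(B')<\dens(B)/2$ with probability at most $1/2$. Hence some $y^*$ satisfies both bounds. The two sets are thick because nonempty slices of a thick set are thick, and so are unions of thick sets.
\end{proof}

Given an optimal protocol for $f\circ g$, we describe a decision tree on input $z$. It maintains a node of the protocol, the set $I$ of unqueried coordinates, and thick sets $A\subseteq X^I$ and $B\subseteq Y^I$. Every point of $A$ or $B$ has a designated extension to all $n$ coordinates. Every pair of such extensions reaches the current node and has gadget value $z_j$ in each coordinate $j\notin I$. We start at the root with $A=X^n$ and $B=Y^n$, and repeat the following until we reach a leaf.
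\begin{itemize}
\item If $\dens(A_{-i})>\dens(A)/(4n\eta)$ for some $i$, query $z_i$ and apply Claim~\ref{claim:query} with $e=z_i$. Each new point inherits the extension of a point from which it was projected. If the condition holds for $B$ instead, exchange the roles of the players. The product $\dens(A)\dens(B)$ grows by a factor of at least $1/(16n\eta)\geq2^{\kappa/4}$.
\item Otherwise, follow the bit sent by at least half of the speaker's extensions, keep the corresponding points, and pass to a thick subset as above. The product $\dens(A)\dens(B)$ shrinks by a factor of at most $4$.
\end{itemize}
The product starts at $1$ and never exceeds $1$, so there are at most $8D(f\circ g)/\kappa$ queries. At the leaf, applying Claim~\ref{claim:query} to each remaining coordinate in turn shows that some input with gadget values $z$ reaches this leaf. Its label is therefore $f(z)$.\qed

\subsection{Proof of Corollary~\ref{cor}}

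We may assume that $f$ is non-constant. Since $r\geq4$, Fact~\ref{fact:rank} gives $D(f\circ g)\geq\frac12\dg(f)\log r$. Multiplying this by \eqref{eq:a} gives
\[
D(f\circ g)^2\geq\frac{\dg(f)\log r}2\cdot\frac{\DT(f)}{\dg(f)}\cdot\frac{c\cdot D(g)}{\log r}=\frac c2\cdot\DT(f)\cdot D(g),
\]
as claimed.\qed

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Let $k=\lfloor\ell/\log\ell\rfloor$. The input of $f$ describes $k$ columns of $\ell$ cells each. A cell holds a mark bit, a type bit and, for every other column, a pointer of $\log\ell$ bits that names a cell of that column. A cell is \emph{marked} if its mark bit is $0$. A marked cell is a \emph{head} if its type bit is $1$, and a \emph{witness} otherwise. A column \emph{wins} if it has exactly one marked cell, this cell is a head, and all its pointers name witnesses. We set $f=1$ exactly when some column wins. Note that a column containing a witness cannot win.

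\subparagraph*{The decision tree lower bound.}
An adversary fixes a whole cell when one of its bits is first queried. It makes the cell unmarked, unless this is the last unfixed cell of its column, in which case it makes the cell a witness. Suppose that a tree stops after fewer than $k\ell$ queries. Keep fixing cells by the same rule until exactly one is left. The other cells of its column are unmarked, and every other column contains a witness. If the last cell is unmarked, then $f=0$. If it is a head that points to the witnesses, then $f=1$. So the tree errs on one of these inputs, and $\DT(f)\geq k\ell\geq\ell^2/(2\log\ell)$.

\subparagraph*{The protocol.}
The players can evaluate any one input bit of $f$ with $m+1$ bits of communication. They proceed in three steps.
\begin{enumerate}
\item For each column $i$, let $x_1,\ldots,x_\ell$ and $y_1,\ldots,y_\ell$ be the gadget inputs for its mark bits, read as integers. Cell $p$ is marked exactly when $x_p\neq y_p$. Alice sends $\sum_px_p$ and $\sum_pp\,x_p$. Bob announces
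\[
p_i=\frac{\sum_pp\,(x_p-y_p)}{\sum_p(x_p-y_p)}
\]
if this is defined and lies in $[\ell]$, and announces $p_i=1$ otherwise. If column $i$ has exactly one marked cell, then $p_i$ is its position. In total this step costs $O(k(m+\log\ell))$ bits.

\item Initially every column is a candidate. While there are two candidates $i\neq i'$, the players evaluate the pointer from cell $p_i$ of column $i$ into column $i'$. They then evaluate the mark and type bits of the cell it names. If that cell is a witness, they discard $i'$, and otherwise they discard $i$. A winning column is never discarded. This step evaluates $(k-1)(\log\ell+2)$ bits.

\item The players decide whether the last candidate wins. They evaluate its $\ell$ mark bits. If exactly one cell is marked, they evaluate its type bit, its pointers, and the mark and type bits of the cells it names. This step evaluates $O(\ell+k\log\ell)$ bits.
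\end{enumerate}
The last candidate wins exactly when $f=1$. Since $k\log\ell\leq\ell$, the total communication is $O(\ell m)$.\qed

\section{Concluding Remarks}

Corollary~\ref{cor} and Theorem~\ref{thm:upper} show that $1/2$ is the best exponent of $\DT(f)$ that holds for all gadgets of large communication complexity. Two questions are not settled here.

\begin{enumerate}
\item Can the subtracted terms in \eqref{eq:b} and \eqref{eq:c} be replaced by constants? For \eqref{eq:c} this would give linear lifting of decision tree complexity with a gadget of constant size, because $D(g)/\log\rk(g)$ is unbounded \cite{GPW}.

The terms cannot simply be deleted. For \eqref{eq:c} this follows from Theorem~\ref{thm:upper}. For \eqref{eq:b}, and already for Theorem~\ref{thm:iyer}, let $f$ accept a $k\times k$ array when some column has exactly one zero. Then $\mathsf s(f)=k^2$, but $\log C(f\circ\EQ_m)=O(k(m+\log k))$. Indeed, an accepted input is certified by revealing one column. A rejected input is certified by giving, for each column, either two unequal pairs or a common value of $\sum_px_p$ and $\sum_py_p$.

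\item What is the best joint dependence on $\DT(f)$ and $D(g)$? For every fixed $m\geq2$, our two bounds for $\EQ_m$ agree up to a factor $O(\sqrt{\log\DT(f)})$. We make no claim that the exponent of $D(g)$ in Corollary~\ref{cor} is optimal.
\end{enumerate}

\begin{thebibliography}{99}
\small

\bibitem{AFS} Y.~Alekseev, Y.~Filmus and A.~Smal. Lifting dichotomies. In \emph{CCC}, 2024.

\bibitem{ABBLSS} A.~Ambainis, K.~Balodis, A.~Belovs, T.~Lee, M.~Santha and J.~Smotrovs. Separations in query complexity based on pointer functions. \emph{J. ACM}, 2017.

\bibitem{BJKS} Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J. Comput. Syst. Sci.}, 2004.

\bibitem{CFKMP} A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir and T.~Pitassi. Query-to-communication lifting using low-discrepancy gadgets. \emph{SIAM J. Comput.}, 2021.

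\bibitem{CKLM} A.~Chattopadhyay, M.~Kouck\'y, B.~Loff and S.~Mukhopadhyay. Simulation theorems via pseudo-random properties. \emph{Computational Complexity}, 2019.

\bibitem{FKNN} T.~Feder, E.~Kushilevitz, M.~Naor and N.~Nisan. Amortized communication complexity. \emph{SIAM J. Comput.}, 1995.

\bibitem{FR} P.~Frankl and V.~R\"odl. Forbidden intersections. \emph{Trans. Amer. Math. Soc.}, 1987.

\bibitem{GL} D.~Gavinsky and S.~Lovett. En route to the log-rank conjecture: new reductions and equivalent formulations. In \emph{ICALP}, 2014.

\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.}, 2016.

\bibitem{GPW} M.~G\"o\"os, T.~Pitassi and T.~Watson. Deterministic communication vs.\ partition number. \emph{SIAM J. Comput.}, 2018.

\bibitem{Iyer} S.~Iyer. Lifting for arbitrary gadgets. arXiv:2503.24351, 2025.

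\bibitem{IR} S.~Iyer and A.~Rao. An XOR lemma for deterministic communication complexity. arXiv:2407.01802, 2024.

\bibitem{KW} V.~Kaibel and S.~Weltge. A short proof that the extension complexity of the correlation polytope grows exponentially. \emph{Discrete Comput. Geom.}, 2015.

\bibitem{KLMY} A.~Knop, S.~Lovett, S.~McGuire and W.~Yuan. Log-rank and lifting for AND-functions. In \emph{STOC}, 2021.

\bibitem{LM} B.~Loff and S.~Mukhopadhyay. Lifting theorems for equality. In \emph{STACS}, 2019.

\bibitem{MM} Y.~Manor and O.~Meir. Lifting with inner functions of polynomial discrepancy. In \emph{APPROX/RANDOM}, 2022.

\bibitem{Mid} G.~Midrij\=anis. Exact quantum query complexity for total Boolean functions. arXiv:quant-ph/0403168, 2004.

\bibitem{NW} N.~Nisan and A.~Wigderson. On rank vs.\ communication complexity. \emph{Combinatorica}, 1995.

\bibitem{Pab} C.~Pabbaraju. Optimal unambiguous DNFs and Alon--Saks--Seymour. arXiv:2608.02533, 2026.

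\bibitem{RY} A.~Rao and A.~Yehudayoff. \emph{Communication Complexity and Applications}. Cambridge University Press, 2020.

\bibitem{RM} R.~Raz and P.~McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica}, 1999.

\bibitem{Zhang} S.~Zhang. On the tightness of the Buhrman--Cleve--Wigderson simulation. In \emph{ISAAC}, 2009.

\end{thebibliography}
\end{document}
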